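\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cores}{cores}
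\DeclareMathOperator{\Sel}{Sel}

\begin{document}

\title{Mod $\ell$ representations of arithmetic fundamental groups\\
lift to $W(\BF)[\sqrt{\ell}]$\\
{\small (Coefficient rings in Serre's conjecture for function fields, $\ell$ odd)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth curve over a finite field of characteristic $p$, and $\BF$ a finite field of odd characteristic $\ell\neq p$. We prove that every representation $\pi_1(X)\to\GL_n(\BF)$ lifts to $W(\BF)[\sqrt\ell]$ once finitely many points are removed from $X$. Nothing is assumed about $n$, the image or the ramification. By examples of Scavia, ramification index $2$ is the best possible. Unless $(n,|\BF|)=(2,3)$, the lift can be taken to be cuspidal automorphic and to preserve the conductors at the boundary of $X$. We also show that the existence of a lift to $W(\BF)$ itself, with Teichm\"uller determinant, is decided modulo $\ell^2$.
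\end{abstract}

\section{Statement of main result: the coefficient ring of a lift}

Throughout, $X$ is a smooth, geometrically irreducible curve over a finite field of characteristic $p$. Its function field is $K$, and $S$ is the set of places of $K$ not on $X$. We fix a finite field $\BF$ of \emph{odd} characteristic $\ell\neq p$, put $W=W(\BF)$, and consider a continuous representation
$$\rhobar:\pi_1(X)\to\GL_n(\BF),\qquad n\geq2 .$$
Let $\eta$ be the Teichm\"uller lift of $\det\rhobar$. By Lafforgue's theorem \cite{Laf}, a finitely ramified, absolutely irreducible $\ell$-adic lift of $\rhobar$ with determinant $\eta$ is attached to a cuspidal automorphic representation of $\GL_n(\mathbf A_K)$. So the analog of Serre's conjecture for $K$ is a lifting problem.

B\"ockle and Khare \cite{BK} produced lifts to $W$ under three hypotheses. The trace zero adjoint representation is irreducible (so $\ell\nmid n$), the image has enough regular elements of a special shape, and at each place of $S$ the ramification is tame or of order prime to $\ell$. Later work weakened the hypotheses at the cost of the coefficient ring. Gaitsgory's theorem \cite{Ga} on de Jong's conjecture \cite{dJ} gives lifts of semisimple $\rhobar$, with no new ramification, over an unspecified finite extension of $W$; see \cite[Theorem 1.5]{Lu2}. Fakhruddin, Khare and Patrikis \cite{FKP2} treated many reducible $\rhobar$ for large $\ell$. Recently Luo \cite{Lu1} proved that every mod $\ell$ representation of any global field, also for $\ell=2$, has a finitely ramified lift. His construction uses rings $W(\BF')[\zeta_{\ell^r}]$, with $\BF'$ an extension of $\BF$ and $r$ large.

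Some extension of $W$ is needed. Whenever $\mu_{\ell^2}\not\subset K(\mu_\ell)$, Scavia \cite[Theorem 1.3]{Sc} has found a representation of $G_K$ over $\BF_\ell$ with no lift to $\BZ/\ell^2$, and hence none to an unramified extension of $\BZ_\ell$. Our main result says that the least possible amount of ramification is always enough, and that the residue field need not grow.

\begin{theorem}\label{main}
Let $\CO$ be the ring of integers of any ramified quadratic extension of $W[1/\ell]$, and suppose $(n,|\BF|)\neq(2,3)$. Then for some finite set $T$ of places of $X$, the representation $\rhobar$ lifts to $\rho:\pi_1(X\setminus T)\to\GL_n(\CO)$, where
\begin{itemize}
\item[(i)] $\det\rho=\eta$;
\item[(ii)] at $v\in S$ the conductors of $\rho$ and $\rhobar$ are equal, and the images of inertia are isomorphic if that of $\rhobar$ has order prime to $\ell$; at $v\in T$ inertia acts unipotently;
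\item[(iii)] the image of $\rho$ contains the kernel of $\SL_n(W)\to\SL_n(\BF)$.
\end{itemize}
Hence $\rhobar$ itself, and not only its semisimplification, is the reduction of an $\CO$-lattice in the Galois representation of a cuspidal automorphic representation.
\end{theorem}

In the excluded case $\rhobar$ lifts to $\BZ_3$, because the group $\GL_2(\BF_3)$ does, and one gets (i)--(iii) after replacing $\BF_3$ by $\BF_9$. So the assertion of the title has no exception. Our second result determines when one can do without $\sqrt\ell$.

\begin{theorem}\label{witt}
Suppose $(n,|\BF|)\neq(2,3)$. For lifts of determinant $\eta$, the following are equivalent.
\begin{itemize}
\item[(a)] $\rhobar$ has a lift $G_K\to\GL_n(W)$, possibly ramified at infinitely many places.
\item[(b)] $\rhobar$ has a lift $G_K\to\GL_n(W/\ell^2)$ whose restriction to each place of $S$ lifts to $W$, and under which inertia at each place of $X$ acts by matrices $1+\ell N$ with $N\in M_n(\BF)$ nilpotent.
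\item[(c)] $\rhobar$ has a lift $\pi_1(X\setminus T)\to\GL_n(W)$, with $T$ finite, which satisfies (iii).
\end{itemize}
\end{theorem}

\begin{cor}\label{cases}
Theorem \ref{main} holds with $W$ in place of $\CO$ in the following cases.
\begin{itemize}
\item[(1)] $\rhobar$ is semisimple and $\ell\geq2n+2$.
\item[(2)] $\ell\nmid n$, the group $H=\rhobar(G_{K(\mu_\ell)})$ is absolutely irreducible, and for no $s\in H$ of order prime to $\ell$ does the centralizer $C_H(s)$ have a quotient of order $\ell$.
\end{itemize}
\end{cor}

Case (2) includes $H=\SL_n(\BF)$ with $|\BF|\geq5$ and $\ell\nmid n$. For odd $\ell$ this is \cite[Theorem 1.1]{BK} without its hypothesis on ramification.

We do not treat $\ell=2$. Nor do we settle the conjecture that every semisimple $\rhobar$ lifts to $W$, which is stated, and a proof of it announced, in \cite[Remark 1.2]{Lu1}.

The method descends from that of Ramakrishna \cite{Ra} and Taylor \cite{Ta}. We use the doubling of auxiliary places from \cite{KLR}, in the pigeonhole form known from the theory of embedding problems \cite[Ch.~IX]{NSW}. We also use the idea of \cite{FKP1}, central to \cite{Lu1} as well, that one can gain precision by revising the last digits of an approximate lift. These tools apply once $\rhobar$ has been lifted, with large image, to high precision. Luo reaches that stage inside $\BF'[t]/(t^h)$, which is why his ring is highly ramified. The new part of our proof concerns the first few steps, where we show that revising a single digit suffices. For the lift modulo the cube of the uniformizer, this revision means solving quadratic and cubic equations.

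\section{Proof of the main result}

We first state a more precise result, Theorem \ref{tech}, and deduce the results of Section 1 from it. Its proof occupies the subsections below. From now on $(n,|\BF|)\neq(2,3)$, and \emph{all lifts have determinant $\eta$}.

Let $\chi$ be the $\ell$-adic cyclotomic character and $\langle\chi\rangle$ its projection to $1+\ell\BZ_\ell$. Fix a generator of $\BZ_\ell(1)$. It identifies the groups $\mu_{\ell^a}$ and $\BZ/\ell^a$. A place $v$, with residue field of order $q_v$, always comes with a decomposition group $G_v\supset I_v$, a Frobenius element $\sigma_v\in G_v$, and an element $\tau_v\in I_v$ which maps to the fixed generator. When we pick a place by the \v{C}ebotarev theorem, we pick these data too. For a finite non-empty set $\Sigma$ of places, $G_\Sigma$ is the Galois group of the maximal extension of $K$ unramified outside $\Sigma$.

Let $A$ be a finite $G_\Sigma$-module of $\ell$-power order, and $A^*=\Hom(A,\mu_{\ell^\infty})$. The group $H^2_c(\Sigma,A)$ consists of the pairs $(c,(b_v)_{v\in\Sigma})$, with $c\in Z^2(G_\Sigma,A)$, $b_v\in C^1(G_v,A)$ and $db_v=c|_{G_v}$, modulo the pairs $(df,(f|_{G_v}+dm_v))$. Poitou--Tate duality (\cite[Ch.~5]{Ne}, \cite[Ch.~VIII]{NSW}) identifies it with the Pontryagin dual of $H^1(G_\Sigma,A^*)$, and we regard its elements as functionals. The class $(0,(z_v))$ becomes $\sum_v\langle z_v,\cdot\rangle_v$, a sum of local Tate pairings. If we enlarge $\Sigma$ and take unramified $b_v$ at the new places, we get an extension of the functional. When $A$ and $\phi$ are unramified at $v$, we have, with a universal sign,
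\begin{equation}\label{local}
\langle z,\phi\rangle_v=\pm\,\phi(\sigma_v)(z(\tau_v)).
\end{equation}
If $q_v\equiv1\bmod\ell^a$, then for characters $\pi,\xi:G_v\to\BZ/\ell^a$ we have
\begin{equation}\label{symbol}
\langle\pi,\xi\rangle_v=\pm\big(\pi(\tau_v)\xi(\sigma_v)-\pi(\sigma_v)\xi(\tau_v)\big).
\end{equation}

Suppose we wish to lift a homomorphism of $G_\Sigma$ through a surjection with kernel $A$, and local lifts $\rho_v$ are given for $v\in\Sigma$. A set-theoretic lift $s$ defines an \emph{obstruction} $o=(c,(b_v))\in H^2_c(\Sigma,A)$ by $s(g)s(g')=c(g,g')s(gg')$ and $s|_{G_v}=b_v\rho_v$. Given local cocycles $z_v$, there is a global lift locally $A$-conjugate to the $z_v\rho_v$ if and only if $o=\sum\langle z_v,\cdot\rangle_v$.

Let $M=\mathfrak{sl}_n(\BF)$, with the adjoint action of $\rhobar$. Let $E$ be the splitting field of $\rhobar$ over $K(\mu_\ell)$, and $\Delta=\Gal(E/K)$. We define $U\subset H^1(\Delta,M^*)$ to consist of the classes $\phi$ with
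$$\phi(\gamma)(N)=0\quad\text{whenever $N\in M$ is nilpotent and }\rhobar(\gamma)N\rhobar(\gamma)^{-1}=\chi(\gamma)N .$$
If $\ell\nmid|\Delta|$, then $U=0$, and $\rhobar$ has a lift $\rho^0$ to $W$ with the same kernel.

\begin{theorem}\label{tech}
Suppose $S\neq\emptyset$. For $v\in S$ let $\rho_v^\circ$ be a lift of $\rhobar|_{G_v}$ to $W$, equal to $\rho^0|_{G_v}$ if $\ell\nmid|\Delta|$. Let $o\in H^2_c(S,M)$ be the obstruction to lifting $\rhobar$ to $W/\ell^2$ with these local lifts. Assume that either
\begin{itemize}
\item[(A)] $\CO=W$ and $o$ vanishes on $U$, or
\item[(B)] $\CO$ is as in Theorem \ref{main} and $\ell$ divides $|\Delta|$.
\end{itemize}
Then $\rhobar$ has a finitely ramified lift $\rho$ to $\CO$ whose image contains the kernel of $\SL_n(\CO)\to\SL_n(\BF)$, such that $\rho|_{I_v}$ is conjugate to $\rho^\circ_v|_{I_v}$ for $v\in S$ and unipotent for $v\notin S$.
\end{theorem}

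\begin{lemma}\label{locallift}
For every place $v$, the representation $\rhobar|_{G_v}$ has a lift $\rho_v^\circ$ to $W$ with the same conductor, such that $\rho_v^\circ(I_v)\cong\rhobar(I_v)$ if the latter group has order prime to $\ell$.
\end{lemma}

The lemma is proved in Section \ref{secLocal}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{witt} and Corollary \ref{cases}]
We may remove a point from $X$ to make $S$ non-empty; in the situation of Theorem \ref{witt}(b) we remove one at which the given lift is unramified. If $\ell\nmid|\Delta|$ then (A) holds and gives everything. So let $\ell$ divide $|\Delta|$. Theorem \ref{main} follows from Lemma \ref{locallift} and case (B).

In Theorem \ref{witt}, (c) implies (a). Let $\rho$ be as in (a) and $v\in X$. Then $\rho(\tau_v)\equiv1\bmod\ell$, and $\log\rho(\tau_v)$ is conjugate to $q_v\log\rho(\tau_v)$, hence nilpotent. This gives (b). Assume (b), and let the $\rho_v^\circ$ be the local lifts it provides. By (\ref{local}), $o$ is a sum of functionals $\phi\mapsto\pm\phi(\sigma_v)(N_v)$, where $v\in X$ and $\tau_v$ acts by $1+\ell N_v$. These vanish on $U$, so (A) gives (c).

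For the corollary it is enough to show $U=0$. In both cases $\ell\nmid n$, so $U$ embeds in $H^1(H,M_n(\BF))$, the group of self-extensions of the $H$-module $\BF^n$. Guralnick \cite[Theorem A]{Gu} proved that a faithful representation of dimension at most $\ell-2$ of a finite group with no non-trivial normal $\ell$-subgroup is semisimple. This settles (1). In case (2), let $\phi\in U$ and $h\in H$, and let $s$ be the prime-to-$\ell$ part of $h$. All multiples of $h-s$ are nilpotent and commute with $h$, so $\tr(\phi(h)h)=\tr(\phi(h)s)$. The map $g\mapsto\tr(\phi(g)s)$ is a homomorphism $C_H(s)\to\BF$, so it is zero. Thus the deformation $h\mapsto(1+\eps\phi(h))h$ has constant trace. Deformations of an absolutely irreducible representation are determined by their traces \cite{Ca}, so $\phi=0$.
\end{proof}

\subsection{Strategy of the proof of Theorem \ref{tech}}

Let $\lambda$ be a uniformizer of $\CO$, with $\lambda=\ell$ in case (A), and put
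$$\CO_m=\CO/\lambda^m,\quad \Fg=\mathfrak{sl}_n(\CO),\quad M_k=\Fg/\lambda^k\Fg,\quad P_m=\ker(\SL_n(\CO)\to\SL_n(\CO_m)),\quad P=P_1 .$$
Thus $M_1=M$, and $P_m/P_{m+k}\cong M_k$ for $k\leq m$. As $\ell$ is odd, $[M,M]=M$, so $P_{2m}$ is the closed commutator subgroup of $P_m$. Put
$$\CG=\{(\sigma,\gamma)\in\GL_n(\CO)\times\Gal(E(\mu_{\ell^\infty})/K)\ :\ \sigma\bmod\lambda=\rhobar(\gamma),\ \det\sigma=\eta(\gamma)\}.$$
A lift of $\rhobar$ to $\CO_m$ defines a homomorphism $G_K\to\CG/P_m$. We call the lift \emph{full} if this is surjective. For $m\geq2$ fullness depends only on the reduction modulo $\lambda^2$.

An \emph{approximate lift of level $m$} consists of a finite set $\Sigma\supset S$, a lift $\rho_m:G_\Sigma\to\GL_n(\CO_m)$, and lifts $\rho_v$ of $\rho_m|_{G_v}$ to $\CO$ for $v\in\Sigma$. We require $\rho_v$ to be conjugate to $\rho_v^\circ$ for $v\in S$, and unipotent on $I_v$ for $v\notin S$. We write $o(\rho_m)\in H^2_c(\Sigma,M)$ for the obstruction to lifting $\rho_m$ to $\CO_{m+1}$ with these local lifts. The key lemma is the following.

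\begin{lemma}\label{key}
Under the hypotheses of Theorem \ref{tech} there are full approximate lifts of every level.
\end{lemma}

Auxiliary ramification can cancel $o(\rho_m)$ except on certain classes, which we call invisible and study in Section \ref{secInv}. Section \ref{secAux} shows how to keep control of Frobenius at the auxiliary places. In Section \ref{secKey} we change $\rho_m$ in its last digit so that $o(\rho_m)$ vanishes on the invisible classes, and so prove the key lemma. In Section \ref{secEnd} we stop the growth of $\Sigma$.

\subsection{Local lifts at ramified places}\label{secLocal}

The lifts below are the minimal lifts of \cite{BK} and \cite[\S2.4.4]{CHT}; compare also \cite[Proposition 4.1]{Lu1}. We give a proof because we must fix the determinant without enlarging $\BF$.

We use a theorem of Isaacs \cite{Is}. For odd $\ell$, an irreducible Brauer character of a finite solvable group has a unique $\ell$-rational lift, and the constituents of this lift on a normal subgroup are $\ell$-rational with irreducible reduction. By uniqueness and \cite{Ca}, a simple $\BF$-module of such a group has a unique lift to $W$ with finite image. We call this its \emph{finite lift}.

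\begin{proof}[Proof of Lemma \ref{locallift}]
Let $V$ be the space of $\rhobar$ and $I=I_v$. The group $I$ is an extension of $\BZ_\ell$ by a group of pro-order prime to $\ell$. So for finite $\BF[I]$-modules $\Ext^2=0$ and $\dim\Ext^1=\dim\Hom$, also after extending $\BF$. The category of continuous $W[I]$-modules finite over $W$ is therefore a product, over the simple modules, of categories of $W'[[t]]$-modules. Here $W'$ is the Witt ring of the endomorphism field of the simple module. We choose $t$ to vanish on the finite lift.

Lift $V|_I$ to a direct sum $\widetilde V$ of modules $W'[[t]]/(t^j)$. Such sums are preserved by conjugation by $\sigma_v$, and homomorphisms between their reductions lift. So $\rhobar(\sigma_v)$ lifts and makes $\widetilde V$ a $G_v$-module. The Swan conductor is unchanged, and $\mathrm{rank}\,\widetilde V^I=\dim V^I$. If $\rhobar(I)$ has order prime to $\ell$, then $I$ has finite image on $\widetilde V$, and this image injects modulo $\ell$.

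It remains to arrange the determinant. Consider the $G_v$-lattices
$$Y_j=\widetilde V[t^j]\big/\big(\widetilde V[t^{j-1}]+t\widetilde V[t^{j+1}]\big).$$
The monodromy operator shows that $\widetilde V[1/\ell]$ is filtered with graded pieces $Y_j[1/\ell]\otimes\chi^i$ for $0\leq i<j$. Any $I$-automorphisms of the $Y_j$ congruent to $1$ come from one of $\widetilde V$. So on each $Y_j$ we may choose any lift of Frobenius that is compatible with $I$.

A composition series of the $G_v$-module $Y_j/\ell$ splits over $I$. By Isaacs' theorem, $Y_j|_I$ is the sum of the restrictions of the finite lifts of the composition factors. We can therefore choose Frobenius so that $Y_j\otimes\langle\chi\rangle^{(j-1)/2}$ is block triangular, with these finite lifts on the diagonal. Then $\det\widetilde V$ has finite order, so it equals $\eta$.
\end{proof}

\subsection{Invisible classes}\label{secInv}

Call $N\in M$ \emph{elementary} if it is nilpotent of rank one. Such matrices generate $M$ as a group. Write $N=\bar gE_{12}\bar g^{-1}$, lift $\bar g$ to $g\in\GL_n(W)$, and put
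$$\tilde N=gE_{12}g^{-1},\qquad d_N(q)=g\diag(q^{1/2},q^{-1/2},1,\dots,1)g^{-1}\quad(q\in1+\ell\BZ_\ell).$$
Then $d_N(q)$ conjugates $\tilde N$ to $q\tilde N$. As $\ell$ is odd, the centralizer of $\tilde N$ in $\SL_n$ is smooth over $W$. We shall often use the following consequence.
\begin{itemize}
\item[$(*)$] Suppose $v$ splits completely in $E$ and $q_v=1$ in $\CO_m$. A lift of $\rhobar|_{G_v}$ to $\CO_m$ which sends $\tau_v$ into $1+\CO_m\tilde N$ and $\sigma_v$ into the centralizer of $\tilde N$ lifts further to $\CO$, with unipotent inertia.
\end{itemize}
To see this, lift the image of $\sigma_v$ within the centralizer and multiply by $d_N(q_v)$. The same works for conjugates of $\tilde N$, and over power series rings.

\subsubsection*{Forms vanishing on commuting pairs}

We write $\Tr$ for the trace from $\BF$ to $\BF_\ell$.

\begin{lemma}\label{forms}
Let $\beta:M\times M\to\BF_\ell$ be biadditive, with $\beta(Y,N)=0$ whenever $N$ is elementary and $[Y,N]=0$. Then there are unique $a\in\BF$ and $z\in\Hom(M,\BF_\ell)$ such that
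$$\beta(Y,Y')=\Tr(a\tr(YY'))+z([Y,Y'])\qquad(Y,Y'\in M).$$
\end{lemma}

\begin{proof}
The first term is symmetric and the second alternating, and $[M,M]=M$. This gives uniqueness. Both terms satisfy the hypothesis.

Let $n=2$, so that $|\BF|\geq5$. Write $\beta(Y,Y')=\sum_\theta\Tr b_\theta(Y,\theta Y')$, with $\theta\in\Gal(\BF/\BF_\ell)$ and $b_\theta$ bilinear over $\BF$. Scaling the two arguments separately shows that $b_\theta(N,\theta N)=0$ for $N=E_{12}-c(E_{11}-E_{22})-c^2E_{21}$. This is an identity $\sum_{0\leq i,j\leq2}b_{ij}c^i\theta(c)^j=0$ for $c\in\BF$, where the $b_{ij}$ are, up to sign, the matrix entries of $b_\theta$. For $\theta=1$ it imposes five independent conditions, which leaves only the four-dimensional space of forms in the statement. For $\theta\neq1$ we may assume, after applying $\theta^{-1}$ if necessary, that $\theta(c)=c^r$ with $r^2\leq|\BF|$. The exponents $i+rj$ are then distinct and less than $|\BF|$, so $b_\theta=0$.

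Let $n\geq3$. Write $(\ ,\ )$ for $\beta$, and put $e_{ij}(x)=xE_{ij}$ and $h_{ij}(x)=x(E_{ii}-E_{jj})$ for $i\neq j$. By hypothesis $(e_{ij}(y),e_{kl}(x))=0$ if $j\neq k$ and $l\neq i$. For diagonal $D$, the value $(D,e_{ij}(x))$ depends only on $D_{ii}-D_{jj}$ and $x$. Consider
\begin{align*}
Y&=e_{12}(y)-h_{12}(cy)-e_{21}(c^2y)+e_{32}(dy)-e_{31}(cdy),\\
N&=e_{13}(x)-h_{13}(dx)-e_{31}(d^2x)+e_{23}(cx)-e_{21}(cdx).
\end{align*}
These commute, and each is elementary or zero. So $(Y,N)=(N,Y)=0$, and likewise for the transposes and for any three distinct indices. Take $d=0$ and the part that is odd in $c$. For distinct $i,j,k$ we get
\begin{equation}\label{four}
(e_{ik}(y),e_{kj}(cx))=(h_{ik}(cy),e_{ij}(x)),\qquad (e_{kj}(y),e_{ik}(cx))=(h_{jk}(cy),e_{ij}(x)),
\end{equation}
and the same identities with the arguments of $\beta$ exchanged. Comparing with $c=1$ shows that $(h_{ik}(y),e_{ij}(x))$ depends only on $xy$. After subtracting a form $z([\ ,\ ])$ we therefore have $(D,e_{ij}(x))=0$ for all diagonal $D$. By the four identities, only the terms $(e_{ij},e_{ji})$ and $(D,D')$ can now be non-zero.

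Put $f_{ij}(y,x)=(e_{ij}(y),e_{ji}(x))$. The equation $(Y,N)=0$ becomes
$$(h_{12}(cy),h_{13}(dx))=f_{12}(y,cdx)-f_{32}(dy,cx)+f_{31}(cdy,x).$$
Decompose according to $\theta$ as before. For $\theta\neq1$ the functions $c\theta(d)$, $\theta(cd)$, $d\theta(c)$ and $cd$ are linearly independent. So $f_{ij}(y,x)=\Tr(a_{ij}xy)$ with $a_{ij}\in\BF$, and
\begin{equation}\label{torus}
(h_{12}(y),h_{13}(x))=\Tr((a_{12}-a_{32}+a_{31})xy)=\Tr((a_{21}-a_{23}+a_{13})xy),
\end{equation}
the second equality coming from the transposes. Hence $a_{ij}-a_{ji}=z_i-z_j$ for suitable $z_i$. Subtracting another form $z([\ ,\ ])$, we obtain $a_{ij}=a_{ji}$.

By (\ref{torus}), the form that remains is symmetric and is determined by the $a_{ij}$. So the symmetric part of the original form is invariant under the diagonal matrices. This holds in every basis, and the conjugates of the diagonal matrices generate $\GL_n(\BF)$. Hence it is invariant under the permutation matrices. So all $a_{ij}$ equal some $a$, and the symmetric part is $\Tr(a\tr(YY'))$.
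\end{proof}

\subsubsection*{$R$-pairs}

An \emph{$R$-pair} $(g,N)$ consists of $g=(\sigma,\gamma)\in\CG$ and a nilpotent $N\in\Fg$ with $\sigma N\sigma^{-1}=\chi(\gamma)N$. These take the place of the $R$-classes of \cite{BK}. For $\phi\in H^1(\CG,M_k^*)$ the value $\phi(g)(N)$ is well defined. We call $\phi$ \emph{invisible} if it vanishes for all $R$-pairs, and we write $U_k$ for the group of invisible classes.

Each pair $(\gamma,N)$ in the definition of $U$ lifts to an $R$-pair. Indeed, lift $\gamma$, put $q=\chi(\gamma)$, and lift $N$ to multiplication by $t$ on $\bigoplus_jY_j\otimes W[t]/(t^j)$. Let $\sigma'$ act on the $j$-th summand as $\langle q\rangle^{-(j-1)/2}$ times the substitution $t\mapsto qt$. Its determinant is a root of unity. The matrix $\rhobar(\gamma)\bar\sigma'^{-1}$ commutes with $N$, and lifts to a matrix $C$ commuting with $t$. We have $\det C=\prod\det(C_j)^j$, where $C_j$ is the induced map on $Y_j$, so we can make $\det C$ a root of unity too. Then $\sigma=C\sigma'$ has the required properties.

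Let $\phi\in U_1$. Its restriction to $P$ is a homomorphism, so it defines a $G_K$-equivariant form
$$\beta_\phi:M\times M\to\mu_\ell,\qquad\beta_\phi(Y,Y')=\phi(1+\lambda Y)(Y').$$
Here and below $1+\lambda Y$ stands for any element of $P$ with that reduction modulo $\lambda^2$. Lemma \ref{forms} applies to $\beta_\phi$, by the smoothness of the centralizers. It gives an element $a(\phi)\in\BF$ and a $G_K$-invariant element $z\in M^*$.

For $z\in(M^*)^{G_K}$, choose $\tilde z\in M_{k+1}^*$ with $\tilde z(\lambda^kY)=z(Y)$. Then $\partial_kz:g\mapsto g\tilde z-\tilde z$ defines a class in $U_k$, and the form of $\partial_1z$ is $-z([\ ,\ ])$. We call the $\partial_1z$ \emph{boundary classes}. For a cocycle $\phi$ with values in $M_2^*$, we define $\bar\phi$ with values in $M^*$ by $\bar\phi(g)(Y)=\phi(g)(\lambda Y)$. This maps $U_2$ to $U_1$ and $\partial_2z$ to $\partial_1z$.

The next lemma is the reason that one digit suffices, even if $\ell$ divides $n$.

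\begin{lemma}\label{rigid}
Let $R=W/\ell^2$ or $\BF[\eps]$, with maximal ideal $(\lambda)$. Let $\Pi$ be $\CG$ or $G_K$, acting on $M_2=\mathfrak{sl}_n(R)$ through a lift $r$ of $\rhobar$. Let $\Pi'$ be a closed normal subgroup which fixes $\mu_{\ell^2}$ and has $r(\Pi')=1+\lambda M$. Let $\phi\in Z^1(\Pi,M_2^*)$ satisfy $\bar\phi|_{\Pi'}=0$. Suppose that $\phi(\gamma)(\tilde N)=0$ whenever $\gamma\in\Pi'$, $r(\gamma)=1+\lambda Y$, $N$ is elementary and $[Y,N]=0$. Then $\bar\phi$ is a coboundary.
\end{lemma}

\begin{proof}
On $\Pi'$ the cocycle $\phi$ is a homomorphism to $\Hom(M_2/\lambda,\mu_\ell)$. It kills $\Pi'\cap\ker r$, so it defines a form $\beta$ as in Lemma \ref{forms}. Changing $\phi$ by a coboundary adds an arbitrary form $z([\ ,\ ])$, so we may assume that $\beta$ is symmetric. For $g\in\Pi$ and $\gamma\in\Pi'$ we have $\phi(g\gamma g^{-1})=g\phi(\gamma)-(g\gamma g^{-1}-1)\phi(g)$. This says that
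$$\beta(Y,Y')-(g\beta)(Y,Y')=\bar\phi(g)([Y,Y']).$$
The left side is symmetric and the right side is alternating. So $\bar\phi(g)=0$.
\end{proof}

\begin{lemma}\label{inv}
\begin{itemize}
\item[(a)] If $\phi\in U_1$ and $\beta_\phi=0$, then $\phi$ is inflated from $U$. In particular $U_1$ is finite.
\item[(b)] If $\CO=W$ and $\ell$ divides $|\Delta|$, then $a(\phi)=0$ for all $\phi\in U_1$. So in this case $U_1$ is spanned by $U$ and the boundary classes.
\item[(c)] If $\CO=W$, or if $\ell$ divides $|\Delta|$, then $\bar\phi$ is a boundary class for all $\phi\in U_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\gamma$ fixes $E$, then $(d_N(\chi(\gamma)),\gamma)$ and $\tilde N$ form an $R$-pair for every elementary $N$. Since $\phi|_P=0$, it follows that $\phi$ vanishes on the kernel of $\CG\to\Delta$. It lies in $U$ because the pairs defining $U$ lift. As every $\phi\in U_1$ vanishes on $P_2$, the same $R$-pairs show that
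\begin{equation}\label{cyc}
\phi((1,\gamma))=0\quad\text{if $\phi\in U_1$, $\gamma$ fixes $E$ and }\chi(\gamma)\equiv1\bmod\lambda^2 .
\end{equation}

(b) After adding a boundary class we have $\beta_\phi(Y,Y')=\Tr(a\tr(YY'))$. Choose $\gamma$ whose image in $\Delta$ has order $\ell$. Then $q=\chi(\gamma)\equiv1\bmod\ell$, and $u=\rhobar(\gamma)$ has order $\ell$. Put $u$ in upper triangular Jordan form, with first block of size $d$, where $2\leq d\leq\ell$. Let $J$ be the nilpotent part of that block. For $c\in\BF$ put
$$Z=cE_{21},\qquad N=\sum_{i=0}^{\ell-1}u^iZu^{-i}=(\Ad u-1)^{\ell-1}Z .$$
The matrix $N$ is supported on the first block, commutes with $u$, and has no entries below the $(\ell-2)$-th superdiagonal. So it is a combination of $J^{\ell-2}$ and $J^{\ell-1}$. As these exponents are prime to $\ell$, we can write $N=c'J'^j$ with $j\in\{\ell-2,\ell-1\}$ and $J'\in J+\BF J^2$.

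Lift $u$ to the unipotent Jordan matrix $\tilde u$ over $W$, and lift $J'$ and $N$ by the same formulas. Let $D$ be the identity off the first block, and on it let $D$ be diagonal in a Jordan basis of $J'$, with entries $q^{(d+1-2i)/(2j)}$. Then $\sigma=D\tilde u$ is an upper triangular lift of $u$ with determinant $1$. The element $g=(\sigma,\gamma)$ and the lift of $N$ form an $R$-pair, so
$$\phi(g^\ell)(Z)=\phi(g)(N)=0 .$$
On the other hand $\sigma^\ell=1+\ell Y$. As $\sigma$ is triangular with $\sigma_{11}\equiv\sigma_{22}\equiv\sigma_{12}\equiv1$, we have $Y_{12}\equiv1\bmod\ell$. By (\ref{cyc}) for $\gamma^\ell$ we get $\phi(g^\ell)(Z)=\beta_\phi(Y,Z)=\Tr(ac)$. Since $c$ is arbitrary, $a=0$.

(c) After adding some $\partial_2z$ we have $\beta_{\bar\phi}(Y,Y')=\Tr(a\tr(YY'))$. On $P_2$ the cocycle $\phi$ is a homomorphism. For $g,g'\in P$, its value on their commutator is $(g-1)\phi(g')-(g'-1)\phi(g)$. Since commutators generate $P_2$, this gives
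\begin{equation}\label{two}
\phi(1+\lambda^2Z)(Y')=2\Tr(a\tr(ZY')).
\end{equation}
Let $\CO=W$ and $g=1+\ell Y$. Then $g^\ell\equiv1+\ell^2Y\bmod\ell^3$ and $\phi(g^\ell)=\ell\phi(g)$. So $2a=a$, and $a=0$.

Let $\CO$ be ramified. Restrict $\phi$ to the subgroup of $\CG$ on which $\sigma\in\GL_n(W)$, and restrict its values to the submodule $\mathfrak{sl}_n(\BF)$ of $M_2$. We get an invisible class for the ring $W$. By (\ref{two}), its invariant is $2a\ell/\lambda^2$. So $a=0$ by (b).

In both cases $\bar\phi|_P=0$, and Lemma \ref{rigid} applies with $\Pi'=P$.
\end{proof}

Finally, for any approximate lift of level $m\geq2$,
\begin{equation}\label{bianchi}
o(\rho_m)\text{ vanishes on the pull-backs of the boundary classes.}
\end{equation}
Indeed, $o(\rho_m)$ is the image under $M_2\to M$ of the obstruction to lifting $\rho_m$ to $\CO_{m+2}$, and $\partial_1z$ becomes a coboundary under the dual map $M^*\to M_2^*$.

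\subsection{Auxiliary places}\label{secAux}

In the first two lemmas, $A$ is a finite $G_\Sigma$-module over $\Lambda=\BZ/\ell^a$.

\begin{lemma}\label{first}
Let $\Omega/K$ be a finite Galois extension, unramified outside $\Sigma$, which splits $A$ and $\mu_{\ell^a}$. Let $(\gamma_j,N_j)$ be a finite family, where the $\gamma_j\in\Gal(\Omega/K)$ act trivially on $A$ and $\mu_{\ell^a}$, and the $N_j$ generate the group $A$. Suppose that $o\in H^2_c(\Sigma,A)$ vanishes on $H^1(\Omega/K,A^*)$.

Then there are a finite set $Q$ of places outside $\Sigma$ and a surjection $v\mapsto j(v)$ onto the set of indices, with $\sigma_v|_\Omega=\gamma_{j(v)}$, such that every extension of $o$ to $H^1(G_{\Sigma\cup Q},A^*)$ has the form $\sum_{v\in Q}\langle z_v,\cdot\rangle_v$ with $z_v(\tau_v)=N_{j(v)}$.
\end{lemma}

\begin{proof}
Consider the functionals $\phi\mapsto\phi(\gamma)(N_j)$ on $H^1(G_\Sigma,A^*)$, for $\gamma|_\Omega=\gamma_j$. A class killed by all of them vanishes on $G_\Omega$, so $o$ lies in the group they generate. By \v{C}ebotarev and (\ref{local}) we find $Q$ and $z_v$ with $o=\sum\langle z_v,\cdot\rangle_v$ on $H^1(G_\Sigma,A^*)$. Repeating a functional $\ell^a$ times, we can make each index occur. An extension of $o$ differs from $\sum\langle z_v,\cdot\rangle_v$ by a functional which kills the classes unramified at $Q$. By local duality, this difference is absorbed by adding unramified classes to the $z_v$.
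\end{proof}

The lemma gives no control of $z_v(\sigma_v)$. To correct it we use the group
$$T(A)=(A\otimes_\BZ A)\big/\langle gY\otimes gY'-\chi(g)Y\otimes Y'\ :\ g\in G_K\rangle .$$
We call an element of $T(A)$ \emph{symmetric} if it is fixed by the exchange of the factors.

\begin{lemma}\label{second}
Let $L/K$ be a finite Galois extension, unramified outside $\Sigma$, which splits $A$ and $\mu_{\ell^a}$. Let $G_L^\flat\subset G_L$ be the closed subgroup generated by commutators and $\ell^a$-th powers. Let $Q$ be a finite set of places outside $\Sigma$ which split completely in $L$. Let $s$ be a homomorphism from $G_{\Sigma\cup Q}$ to a finite group with normal subgroup $A$, inducing the given action on $A$, and suppose that
$$s(\tau_v)=N_v\in A,\qquad s(\sigma_v)=e_vb_v,\quad e_v\in A\qquad(v\in Q).$$
Let $(b_j,N_j)$ be a finite family such that $b_j\in s(G_L^\flat)$ and the $N_j$ generate $A$. Assume that $\sum_vN_v\otimes e_v$ is symmetric in $T(A)$.

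Then there are a finite set $Q'$ of further places, split completely in $L$, and a cocycle $h\in Z^1(G_{\Sigma\cup Q\cup Q'},A)$, such that $hs$ sends $(\sigma_v,\tau_v)$ to $(b_v,N_v)$ for $v\in Q$ and to one of the $(b_j,N_j)$ for $v\in Q'$. The cocycle $h$ is a sum of corestrictions $\cores_{L/K}(\pi\otimes N_j)$, where the characters $\pi:G_L\to\Lambda$ are unramified outside $Q'$ and trivial at all places above $\Sigma$. In particular $h$ is locally a coboundary at $\Sigma$. We may assume that every $(b_j,N_j)$ occurs in $Q'$.
\end{lemma}

\begin{proof}
Put $G=\Gal(L/K)$, and give $\Lambda[G]$ the involution $g^*=\chi(g)g^{-1}$. The choice of $G_v$ singles out a place of $L$ above $v\in Q$, again written $v$. We have $s(\tau_{gv})=\chi(g)^{-1}gN_v$. We call $e_v$ the error at $v$.

\emph{Claim.} Given $\alpha_v\in\Lambda[G]$ for $v\in Q$ and an index $j$, there is a corestriction $h$ of the stated kind with the following effect. For $v\in Q$ it keeps $N_v$ and replaces $e_v$ by $e_v+2\alpha_vN_j$. It adds two places $w$ to $Q$, each with $(b_w,N_w)=(b_j,N_j)$ and $e_w=\sum_v\alpha_v^*N_v$.

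Write $\alpha_v=\sum_gy_{gv}g^{-1}$. Let $\Sigma'\supset\Sigma\cup Q$ be finite, and let $y_u\in\Lambda$ be given also at the places $u$ of $L$ above $\Sigma'\setminus(\Sigma\cup Q)$. Choose $\gamma\in G_L^\flat$ with $s(\gamma)=b_j$. Choose a place $w$ of $L$, split completely over $K$ and not above $\Sigma'$, such that $\sigma_w$ agrees with $\prod_u\tau_u^{y_u}\cdot\gamma$ under $s$ and under all characters $\xi:G_L\to\Lambda$ unramified outside $\Sigma'$. Then
$$s(\sigma_w)=\Big(\sum_v\alpha_v^*N_v\Big)b_j,\qquad \xi(\sigma_w)=\sum_uy_u\xi(\tau_u).$$
By (\ref{symbol}) and Poitou--Tate duality for $L$, there is a character $\pi_w:G_L\to\Lambda$ which is ramified only at $w$, is trivial above $\Sigma$, and has $\pi_w(\tau_w)=1$ and $\pi_w(\sigma_u)=y_u$.

For two such places $w,w'$, reciprocity applied to $\pi_w$ and a conjugate of $\pi_{w'}$ gives
\begin{equation}\label{recip}
\pi_w(\sigma_{gw'})=\chi(g)\,\pi_{w'}(\sigma_{g^{-1}w})\qquad(gw'\neq w).
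\end{equation}
Put $f_w(g)=\pi_w(\sigma_{gw})$ for $g\neq1$. By (\ref{recip}), $f_w(g)=\chi(g)f_w(g^{-1})$. Choose places $w_1,w_2,\dots$ in turn, enlarging $\Sigma'$ each time, so that $\pi_{w_k}(\sigma_{gw_i})=-f_{w_i}(g)$ for $i<k$ and $g\neq1$. Two of these places, $w$ and a later one $w'$, have $f_w=f_{w'}$. By (\ref{recip}), $\pi=\pi_w+\pi_{w'}$ vanishes on $\sigma_{gw}$ and on $\sigma_{gw'}$ for all $g\neq1$. After changing $\sigma_w$ and $\sigma_{w'}$ by inertia elements, it vanishes on these too. On $G_L$, the cocycle $h=\cores(\pi\otimes N_j)$ is given by $\gamma\mapsto\sum_g\pi(g\gamma g^{-1})g^{-1}N_j$. The claim follows.

We apply the claim repeatedly. The group $s(G_L^\flat)$ does not change, since $h$ vanishes on $G_L^\flat$. First take all $\alpha_v=0$, once for each $j$. After this the $N_v$ generate $A$.

In general the claim changes $\sum N_v\otimes e_v$ by $2(Y\otimes N_j+N_j\otimes Y)$, where $Y=\sum\alpha_v^*N_v$ is now arbitrary. These elements generate the symmetric part of $T(A)$. So we can make $\sum N_v\otimes e_v=0$.

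Now $T(A)=A\otimes_{\Lambda[G]}A$, where the first factor is a right module through the involution. By right exactness of the tensor product, $(e_v)_v$ is a sum of vectors $(\alpha_vN_j)_v$ with $\sum\alpha_v^*N_v=0$. The claim removes these vectors one at a time, and creates no errors at the new places.
\end{proof}

For $A=M$ the hypothesis of symmetry reduces to a simpler one.

\begin{lemma}\label{bracket}
Let $(N_v,e_v)_{v\in Q}$ be pairs in $M$, where the $N_v$ are elementary and every elementary matrix occurs among them. Suppose that $z(\sum_v[N_v,e_v])=0$ for all $z\in(M^*)^{G_K}$. Then there are $Y_v\in M$ commuting with $N_v$ such that $\sum N_v\otimes(e_v-Y_v)$ is symmetric in $T(M)$.
\end{lemma}

\begin{proof}
A functional on $T(M)$ which kills the symmetric elements and all $N_v\otimes Y$ with $[N_v,Y]=0$ is an equivariant alternating form as in Lemma \ref{forms}. So it is $z([\ ,\ ])$ with $z$ invariant, and it kills $\sum N_v\otimes e_v$.
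\end{proof}

Now let $G_\Sigma$ act on $M_2=\mathfrak{sl}_n(R)$ through a lift of $\rhobar$ to $R=W/\ell^2$ or $\BF[\eps]$. Let $h\in Z^1(G_\Sigma,M)$, and let $z_v\in Z^1(G_v,M_2)$ lift $h|_{G_v}$ for $v\in\Sigma$. If $f$ is a cochain lifting $h$, we put
$$\delta(h,z)=(df,(f|_{G_v}-z_v))\in H^2_c(\Sigma,M),$$
where $M$ is identified with $\lambda M_2$.

\begin{lemma}\label{linear}
Let $L/K$ be a finite Galois extension, unramified outside $\Sigma$, which contains $E(\mu_{\ell^2})$ and splits $M_2$. Let $\kappa\in H^2_c(\Sigma,M)$. For $v\in\Sigma$ let $z_v\in Z^1(G_v,M_2)$ be a cocycle whose reduction takes values in a line of $M$. Suppose that
$$\kappa(\bar\phi)+\sum_{v\in\Sigma}\langle z_v,\phi\rangle_v=0\qquad\text{for all }\phi\in H^1(L/K,M_2^*).$$
Then there are a finite set $Q$ of further places, split completely in $L$, and $h\in Z^1(G_{\Sigma\cup Q},M)$ with the following properties. After changing the $z_v$ by coboundaries, they lift $h|_{G_v}$ for $v\in\Sigma$. For $v\in Q$, the matrix $h(\tau_v)$ is elementary and commutes with $h(\sigma_v)$. For any local lifts $z_v$ at $Q$, we have $\delta(h,z)=\kappa$ on $H^1(L/K,M^*)$.
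\end{lemma}

\begin{proof}
Let $\kappa=(c,(b_v))$. Apply Lemma \ref{first} to the negative of $(c,(b_v+z_v))\in H^2_c(\Sigma,M_2)$, with $\Omega=L$ and the family of all $(1,x\tilde N)$, where $x\in R^\times$ and $N$ is elementary. We get $Q$ and further $z_v$ such that $(c,(b_v+z_v))=(df,(f+dm_v))$ over $\Sigma\cup Q$. Replace $z_v$ by $z_v-dm_v$. The reduction $h$ of $f$ is then a cocycle with $\delta(h,z)=\kappa$ on $H^1(G_\Sigma,M^*)$.

For $z\in(M^*)^{G_K}$, form $h\cup h\in H^2(K,\mu_\ell)$ using the pairing $z([\ ,\ ])$. Its local invariants vanish outside $Q$. By (\ref{symbol}) and reciprocity, $z(\sum_{v\in Q}[h(\tau_v),h(\sigma_v)])=0$. So Lemma \ref{bracket} provides $Y_v$. We apply Lemma \ref{second}, with $\Lambda=\BZ/\ell^2$, to the homomorphism to $M\rtimes\Gal(L/K)$ defined by $h$, taking $b_v=Y_v$ and the family of all $(1,N)$ with $N$ elementary.

The corestrictions that this adds to $h$ lift to $M_2$-valued cocycles which are locally trivial at $\Sigma$. So they change $\delta(h,z)$ only by local terms at places split completely in $L$. Such terms vanish on $H^1(L/K,M^*)$.
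\end{proof}

\subsection{Proof of the key lemma}\label{secKey}

Let $\rho_m$ be a full approximate lift and $k\leq m$. Consider on $H^1(G_\Sigma,M_k^*)$ the functionals
\begin{equation}\label{func}
\phi\mapsto\phi(\gamma)(N),\qquad(g,N)\text{ an $R$-pair},\quad\gamma\in G_\Sigma\text{ with image }g\text{ in }\CG/P_m .
\end{equation}
A class killed by all of them vanishes on the kernel of $G_\Sigma\to\CG/P_m$, as the pairs $(1,\tilde N)$ show. So it is the pull-back of an invisible class.

Each functional (\ref{func}) is realized at a place. Choose $v\notin\Sigma$ with $\sigma_v$ very close to $\gamma$. Over $\CO[1/\ell]$ there is a cocharacter of $\SL_n$ which acts on $N$ with weight $2$. Multiplying the first component of $g$ by a value of it near $1$, we get a lift $\sigma\in\GL_n(\CO)$ of $\rho_m(\sigma_v)$, of the right determinant, with $\sigma N\sigma^{-1}=q_vN$. So we have the local lifts
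\begin{equation}\label{fam}
\sigma_v\mapsto\sigma,\qquad\tau_v\mapsto\exp(xN)\qquad(x\in\ell\CO).
\end{equation}
Taking $x=\lambda^i$ with $i\geq k$, in place of $x=0$, changes the lift modulo $\lambda^{i+k}$ by the cocycle $z_v:\sigma_v\mapsto0$, $\tau_v\mapsto N$. By (\ref{local}), $\langle z_v,\cdot\rangle_v$ is the functional (\ref{func}), up to sign.

\subsubsection*{Raising the level}

\begin{lemma}\label{step}
Let $\rho_m$ be a full approximate lift of level $m$. Suppose either that $m\geq2$ and $o(\rho_m)$ vanishes on the pull-back of $U_1$, or that $m=1$, $\CO=W$ and $o(\rho_m)$ vanishes on $U$. Then $\rho_m$ is the reduction of an approximate lift of level $m+1$.
\end{lemma}

\begin{proof}
By hypothesis $o(\rho_m)$ is a sum of functionals (\ref{func}) with $k=1$. Add corresponding places to $\Sigma$, with the local lifts (\ref{fam}) for $x=\lambda^m$. The obstruction then vanishes on all classes unramified outside the old $\Sigma$. In particular it vanishes on $H^1(\Omega/K,M^*)$, where $\Omega$ is the splitting field of $\rho_m$ over $L=E(\mu_{\ell^{m+1}})$.

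For each elementary $N$ let $\gamma_N\in\Gal(\Omega/L)$ satisfy $\rho_m(\gamma_N)=1+\lambda\tilde N$. Lemma \ref{first}, for the family $(\gamma_N,N)$, gives a lift $s:G_{\Sigma\cup Q}\to\GL_n(\CO_{m+1})$. It has the prescribed behaviour at $\Sigma$, and for $v\in Q$
$$s(\tau_v)=1+\lambda^mN_v,\qquad s(\sigma_v)=(1+\lambda^me_v)b_v,\qquad b_v=1+\lambda\tilde N_v .$$

We now secure the hypothesis of Lemma \ref{bracket}. If $m=1$, consider the obstruction in $H^2(K,M)$ to lifting $s$ to $W/\ell^3$. It is locally trivial outside $Q$. At $v\in Q$, its image under $z\in(M^*)^{G_K}$ has invariant $\pm z([N_v,e_v])$, by the tame relation. So the hypothesis holds by reciprocity.

If $m\geq2$, we may conjugate $b_v$ and $\tilde N_v$ by $1+\lambda^{m-1}Z$. This changes $e_v$ by $[N_v,Z]$, and so changes $[N_v,e_v]$ by $-2\tr(ZN_v)N_v$. As the $N_v$ span $M$, we can arrange that $\sum[N_v,e_v]=0$.

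By Lemma \ref{bracket} we can now multiply the $b_v$ by elements of $P_m$ centralizing $\tilde N_v$, so that $\sum N_v\otimes e_v$ becomes symmetric. Apply Lemma \ref{second} with the family of all $(1,N)$, $N$ elementary. By $(*)$, the resulting representation lifts locally to $\CO$ at $Q\cup Q'$.
\end{proof}

\begin{lemma}\label{high}
If there is a full approximate lift of level $m\geq3$, then there is one of level $m+1$.
\end{lemma}

\begin{proof}
Put $\kappa=-o(\rho_m)$. By Lemma \ref{inv}(c) and (\ref{bianchi}), the functional $\phi\mapsto\kappa(\bar\phi)$ on $H^1(G_\Sigma,M_2^*)$ kills the pull-backs of invisible classes. So it is a sum of functionals (\ref{func}) with $k=2$.

Let $L/K$ be a finite Galois extension, unramified outside $\Sigma$, which splits $\rho_m$, $\mu_{\ell^{m+1}}$ and the pull-back of $U_1$. Add to $\Sigma$ places realizing the functionals, with the unramified lifts (\ref{fam}) and the cocycles $z_v$ described there. Put $z_v=0$ at the old places. Lemma \ref{linear} gives $Q$ and $h$.

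Then $\rho_m'=(1+\lambda^{m-1}h)\rho_m$ is an approximate lift. Its local lifts are conjugates of the $\rho_v$ at the old places, conjugates of (\ref{fam}) with $x=\lambda^{m-1}$ at the added places, and are given by $(*)$ at $Q$. The group $P_{m-1}/P_{m+1}\cong M_2$ is abelian, so the definitions give $o(\rho_m')=o(\rho_m)+\delta(h,z)$. This vanishes on $H^1(L/K,M^*)$. Since $\rho_m'\equiv\rho_m\bmod\lambda^2$, the pull-back of $U_1$ has not changed, and Lemma \ref{step} applies to $\rho_m'$.
\end{proof}

\subsubsection*{The passage from level two to level three}

There is an approximate lift $\rho_2$ of level $2$, not necessarily full. If $\ell\nmid|\Delta|$ we take $\rho^0$. Otherwise we use Lemma \ref{step} in case (A), and in case (B) we take $\rhobar$ itself over $\CO_2=\BF[\lambda]/(\lambda^2)$, with the local lifts $\rho_v^\circ$. As $P/P_3$ is not abelian, $o(\rho_2)$ does not depend linearly on the last digit.

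A finite-dimensional $\BF_\ell$-subspace $\CV\subset Z^1(G_{\Sigma\cup Q},M)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item Each $h\in\CV$ is locally a coboundary at $\Sigma$.
\item Each $v\in Q$ splits completely in the splitting field of $\rho_2$ and $\mu_{\ell^3}$.
\item For each $v\in Q$ there is an elementary $N_v$ with $h(\tau_v)\in\BF N_v$ and $[h(\sigma_v),N_v]=0$ for all $h\in\CV$.
\end{itemize}

Let $h_1,\dots,h_r$ be a basis of $\CV$, and let $\Fm$ be the maximal ideal of $\CO[[x_1,\dots,x_r]]$. The representation $(1+\sum x_ih_i)\rho_2$ modulo $\Fm^2$ has local lifts to the power series ring: conjugates of the $\rho_v$ at $\Sigma$, and those of $(*)$ at $Q$. The obstruction to lifting it modulo $\Fm^3$ lies in $H^2_c(\Sigma\cup Q,M)\otimes_\BF\Fm^2/\Fm^3$. Specialize $x_i$ to integer multiples of $\lambda$. We obtain approximate lifts $\rho_h=(1+\lambda h)\rho_2$ for $h\in\CV$, whose obstructions $o(h)$ have these properties.
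\begin{itemize}
\item[(1)] $o(h)$ is a polynomial of degree at most $2$ in $h$.
\item[(2)] For the lift $\rho_2=\rhobar$ of case (B), it has no linear term. Indeed, all the data can then be chosen over $W[[x_1,\dots,x_r]]$, so the monomials $\lambda x_i$ do not occur.
\item[(3)] Its polarization $B(h',h)=o(h'+h)-o(h')-o(h)+o(0)$ is $\delta(h,z)$, formed for the lift $(1+\eps h')\rhobar$ to $\BF[\eps]$, with $z_v$ a coboundary for $v\in\Sigma$. To see this, specialize to $\BF[\eps,\eps']/(\eps^2,\eps'^2)$.
\end{itemize}
In (3), the choice of the coboundaries does not matter, because the extension $M_2$ splits locally at $\Sigma$. For $\psi\in H^1(\Delta,M^*)$ put $B_\psi(h',h)=B(h',h)(\psi)$. This does not depend on the local lifts at $Q$, where $\psi$ is locally trivial.

If $\phi\in U_1$ has pull-back $\phi^h$ along $\rho_h$, then
\begin{equation}\label{pull}
\phi^h=\phi^0+\beta_\phi(h,\cdot).
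\end{equation}
So the conditions $o(h)(\phi^h)=0$ required by Lemma \ref{step} are equations of degree at most $3$ in $h$.

Any admissible space can be enlarged. Apply Lemma \ref{second} to the zero cocycle, with $\Sigma\cup Q$ in place of $\Sigma$, no places to correct, and $L$ the splitting field of $\rho_2$, $\mu_{\ell^3}$ and $\CV$. We get a cocycle which is locally trivial at $\Sigma\cup Q$. At its own ramified places it vanishes on $\sigma_v$, and its values on the $\tau_v$ are elementary and generate $M$. We call such a cocycle a \emph{block}. If $h$ is a non-zero combination of successive blocks, then $\rho_h$ is full, because the inertia groups generate $P/P_2$.

\begin{lemma}\label{rank}
There are admissible spaces on which the forms $B_\psi$, for all non-zero $\psi\in H^1(\Delta,M^*)$, have arbitrarily large rank.
\end{lemma}

\begin{proof}
It suffices to enlarge a given $\CV$ so that the rank of a given $B_\psi$ increases. Among the non-zero combinations of $\dim\CV+1$ new blocks there is an $h'$ with $B_\psi(h',\CV)=0$. We need an admissible space containing $\CV$, $h'$ and some $h$ with $B_\psi(h',h)\neq0$.

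Let $\Sigma'$ contain all the places used so far, and let $M_2$ be defined by $(1+\eps h')\rhobar$. Let $\Pi'$ be the absolute Galois group of the splitting field of $\rho_2$, $\mu_{\ell^3}$ and $\CV$. Then $h'(\Pi')=M$. Let $\Phi\subset H^1(G_{\Sigma'},M_2^*)$ be the common kernel of the functionals
$$\phi\mapsto\phi(\gamma)(N),\qquad\gamma\in\Pi',\quad N\text{ elementary},\quad[h'(\gamma),N]=0 .$$
By Lemma \ref{rigid}, $\psi$ is not of the form $\bar\phi$ with $\phi\in\Phi$. So there is a $\kappa\in H^2_c(\Sigma',M)$ which kills all these $\bar\phi$ and has $\kappa(\psi)\neq0$.

The functional $\phi\mapsto\kappa(\bar\phi)$ is then a sum of the displayed ones. Add corresponding places to $\Sigma'$, with the cocycles $z_v:\sigma_v\mapsto0$, $\tau_v\mapsto N$, and put $z_v=0$ at the old places. Apply Lemma \ref{linear}, with $L$ the fixed field of the kernel of $h'|_{\Pi'}$. The resulting $h$ spans an admissible space together with $\CV$ and $h'$, and $B_\psi(h',h)=\kappa(\psi)$ by (3).
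\end{proof}

The second part of the next lemma uses the diagonalization method of Birch \cite{Bi}.

\begin{lemma}\label{solve}
Let $F:\CV\to\BF_\ell^d$ be a polynomial map of degree at most $2$ on a finite $\BF_\ell$-vector space. Suppose that the polarization of every non-trivial linear combination of its components has rank at least $r$.
\begin{itemize}
\item[(a)] If $r\geq2d$, then $F$ is surjective.
\item[(b)] Suppose that $F$ has no linear term, and let $f:\CV\to\BF_\ell^{d'}$ be the sum of a linear and a homogeneous cubic map. If $r$ is large in terms of $d$, $d'$ and $\ell$, then $F$ and $f$ have a common zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Count a fibre with additive characters. Each of the $\ell^d-1$ non-trivial Gauss sums has absolute value at most $|\CV|\ell^{-r/2}$.

(b) Let $F_2=F-F(0)$, with polarization $B$, and write the cubic part of $f$ as $C(h,h,h)$ with $C$ trilinear. Passing to a subspace of codimension $c$ lowers ranks by at most $2c$. Choose a subspace $\CW$ on which all the ranks are still large, but whose dimension is much smaller than $r$.

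Consider the $h$ such that $B(h,\CW)=0$, and such that $C$ vanishes whenever one argument is $h$ and the other two lie in $\CW$. They form a subspace of codimension bounded in terms of $d$, $d'$ and $\dim\CW$. By (a), it contains an $h_1$ with $F_2(h_1)=-F(0)/2$. Now pass to the subspace of $\CW$, of codimension at most $3d'$, on which $C$ vanishes whenever the other two arguments are $h_1$. For $h$ in this subspace,
$$F_2(h_1-h)=F_2(h_1)+F_2(h),\qquad f(h_1-h)=f(h_1)-f(h).$$
Repeat the construction inside it, until $\ell^{d'}+1$ vectors $h_i$ have been found. Two of them have the same value of $f$, and their difference is a common zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We first find an approximate lift of level $2$ whose obstruction vanishes on the pull-back of $U_1$. If $\ell\nmid|\Delta|$, then $\rho^0$ is one. Otherwise take $\CV$ as in Lemma \ref{rank}, and let $F(h)$ be the restriction of $o(h)$ to $H^1(\Delta,M^*)$.

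In case (A), Lemma \ref{solve}(a) gives $h$ with $F(h)=0$. By Lemma \ref{inv}(b) and (\ref{bianchi}), $\rho_h$ has the required property.

In case (B), (\ref{cyc}) shows that $\phi^0\in H^1(\Delta,M^*)$ for every $\phi\in U_1$. Let $f(h)$ have the components $o(h)(\beta_\phi(h,\cdot))$, where $\phi$ runs through a basis of $U_1$. By (2), $f$ is the sum of a linear and a cubic map. Lemma \ref{solve}(b) gives a common zero $h$ of $F$ and $f$. By (\ref{pull}), $\rho_h$ has the required property.

Now take the lift just found as $\rho_2$, and let $\CV$ be spanned by more than $3\dim_{\BF_\ell}U_1$ successive blocks. The equations $o(h)(\phi^h)=0$ have the solution $h=0$. By the Chevalley--Warning theorem they have a non-zero solution $h$. Then $\rho_h$ is full, and Lemma \ref{step} raises it to level $3$. Lemma \ref{high} gives all higher levels.
\end{proof}

\subsection{Proof of Theorem \ref{tech}}\label{secEnd}

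This part follows the lines of \cite[\S6]{FKP1} and of the last two steps of \cite{Lu1}. By Lazard \cite{Laz}, the groups $H^i(P,\Fg)$ are finitely generated, and they are torsion for $i\leq1$. The same holds for the dual lattice. By inflation--restriction there is therefore a constant $c\geq1$ such that $\lambda^c$ kills $H^i(\CG,M_k)$ and $H^i(\CG,M_k^*)$, for $i\leq1$ and all $k$.

We use the following observation twice. If $j<k\leq m-j$, then, for the same local lifts, the obstruction to lifting $\rho_m\bmod\lambda^{m-j}$ to $\CO_{m-j+k}$ is $\lambda^j$ times the obstruction to lifting $\rho_m$ to $\CO_{m+k}$. Both lie in $H^2_c(\Sigma,M_k)$, and one set-theoretic lift computes both.

\subsubsection*{Uniform local conditions}

Put $k=c+1$. By Lemma \ref{key}, fix a full approximate lift of level $4k$, with set of places $\Sigma_0$. Let $L$ be the splitting field of its reduction modulo $\lambda^{2k}$ and of $\mu_{\ell^{2k}}$. Choose an $\ell^{2k}$-th power $q_0\neq1$ in $\chi(G_L)$, and a diagonal matrix $s_0\in P_{4k}$ with distinct entries such that $(s_0)_{11}=q_0(s_0)_{22}$.

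We call a local lift \emph{regular} if it is $\GL_n(\CO)$-conjugate to
$$\sigma_v\mapsto s,\qquad\tau_v\mapsto1+xE_{12}\qquad(x\in\lambda\CO),$$
where $s\in P$ is diagonal, $s_{11}=q_vs_{22}$, and the differences of the entries of $s$ have the same valuations as those of $s_0$. If $q_v$ is close to $q_0$, there is such an $s$ close to $s_0$.

\emph{Claim 1.} There are full approximate lifts of every level $m\geq4k$ whose local lifts are conjugates of the fixed ones at $\Sigma_0$, and regular at the other places.

We use induction, keeping the reduction modulo $\lambda^{2k}$ fixed. Let $b$ be large, and let $\Omega$ be the splitting field of $\rho_m$ and $\mu_{\ell^b}$. The obstruction to lifting $\rho_m\bmod\lambda^{m-c}$ to $\CO_{m+1}$ is divisible by $\lambda^c$, so it vanishes on $H^1(\Omega/K,M_k^*)$. Apply Lemma \ref{first}. For the family we take the elements of $\Gal(\Omega/L)$ on which $(\rho_m,\chi)$ has the value $(gs_0g^{-1},q_0)$, paired with the multiples of $gE_{12}g^{-1}$; here $g$ runs through a sufficiently large finite subset of $\GL_n(\CO)$.

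We get a lift $s$ to $\CO_{m+1}$ with $s(\tau_v)=N_v$ and $s(\sigma_v)=e_v\cdot gs_0g^{-1}$ at the new places. Put $A=P_{m+1-2k}/P_{m+1}\cong M_{2k}$. Both $N_v$ and $e_v$ lie in $\lambda^kA$. The group $P_k$ fixes $\lambda^kA$, and $\lambda^kA=\sum_{g\in P_k}(g-1)A$. By fullness, $N_v\otimes e_v=0$ in $T(A)$.

Now apply Lemma \ref{second} to $(s,\chi\bmod\ell^b)$, with $\Lambda=\BZ/\ell^{2k}$ and the same kind of family. This is permitted, because $P_{4k}$ is the commutator subgroup of $P_{2k}$, so that $(gs_0g^{-1},q_0)$ lies in the image of $G_L^\flat$. For large $b$, the new places have regular lifts. This proves Claim 1.

\medskip

For such an approximate lift and $v\in\Sigma$, let $G_v$ act on $\Fg$ through $\rho_v$. Let $\CZ_v'\subset Z^1(G_v,\Fg)$ be spanned over $\CO$ by the coboundaries and by the following cocycles.
\begin{itemize}
\item For $v\in\Sigma_0$: the unramified cocycles $\sigma_v\mapsto Y$ with $Y\in\Fg^{I_v}$.
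\item For $v\notin\Sigma_0$, in the basis of the definition of a regular lift: the unramified cocycles $\sigma_v\mapsto Y$ with $Y$ diagonal and $Y_{11}=Y_{22}$, and the cocycle $\sigma_v\mapsto0$, $\tau_v\mapsto E_{12}$.
\end{itemize}
In both cases $\CZ_v'$ has rank $n^2-1$. Let $\CZ_v$ be its saturation. Then $\lambda^{c'}\CZ_v\subset\CZ_v'$ for a constant $c'$ independent of $m$ and $v$. For $\Sigma_0$ this is clear. For a regular lift it follows by looking at the values at $\sigma_v$ of the coboundaries of the $E_{ij}$, which are $(s_{ii}/s_{jj}-1)E_{ij}$.

\subsubsection*{Bounding the dual Selmer group}

We now free the letter $k$. For $k\leq m$, let $\Sel_k\subset H^1(G_\Sigma,M_k)$ be defined by the images of the $\CZ_v$, and let $\Sel_k^*\subset H^1(G_\Sigma,M_k^*)$ be defined by their annihilators. Let $Z_k$ be the module of cocycles with class in $\Sel_k$. The image of $\CZ_v$ in $H^1(G_v,M_k)$ has order $|H^0(G_v,M_k)|$. So the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} gives
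\begin{equation}\label{wiles}
|Z_k|=|M_k|\cdot|\Sel_k^*|\,/\,|H^0(K,M_k^*)| .
\end{equation}
Let $c''$ bound the lengths of all the $H^0(K,M_k^*)$.

\emph{Claim 2.} If $j<k$ and $\lambda^j\Sel_k=0$, then $\lambda^{j+2c''}\Sel_k^*=0$.

As the $\CZ_v$ are saturated, $Z_k[\lambda^j]\cong Z_j$. The module $\lambda^jZ_k$ consists of coboundaries, so it has at most $n^2-1$ generators and order at most $|M_{k-j}|$. By (\ref{wiles}), the length of $\Sel_k^*$ exceeds that of $\Sel_j^*$ by at most $c''$. The map $\Sel_j^*\to\Sel_k^*$ has kernel of length at most $c''$, hence cokernel of length at most $2c''$. This proves Claim 2.

\medskip

The Lie algebra of $P$ acts absolutely irreducibly on $\Fg[1/\ell]$. So for some constant $C$, the $\BZ_\ell$-algebra generated by $P$ in $\End_\CO(\Fg)$ contains $\lambda^C\End_\CO(\Fg)$. Put $t=\lfloor k/2\rfloor+1$ and $j=t+c+C$. Fix $k$ so large that $j':=j+2c''+c'<k$, and then fix an approximate lift as in Claim 1, of level $m\geq2k$.

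\emph{Claim 3.} After adding to $\Sigma$ finitely many places with unramified regular lifts, we have $\lambda^{j+2c''}\Sel_k^*=0$.

If this fails, then by Claim 2 there are $\psi\in\Sel_k$ and $\phi\in\Sel_k^*$, neither of them killed by $\lambda^j$. It suffices to add one place so that the length of $\Sel_k$ drops.

Let $\Omega$ be the splitting field of $\rho_m$ and $\mu_{\ell^b}$, with $b$ large. The restriction of $\psi$ to $G_\Omega$ is not killed by $\lambda^{j-c}$, and its image is $P$-stable. So this image contains $M_k[\lambda^t]$. Likewise $\phi(G_\Omega)\supset M_k^*[\lambda^t]$.

Consider the coset of $G_\Omega$ on which $(\rho_m,\chi\bmod\ell^b)$ has the value $(s_0,q_0)$. We want an element $\gamma$ of it such that $\lambda^{t-1}$ kills neither $\psi(\gamma)_{11}-\psi(\gamma)_{22}$ nor the restriction of $\phi(\gamma)$ to $\CO_kE_{12}$. Each condition fails on at most one coset of a subgroup of index at least $\ell\geq3$. So $\gamma$ exists. Add a place $v$ with $\sigma_v$ close to $\gamma$, and give it an unramified regular lift.

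A class $z$ in the new Selmer group has $z(\tau_v)=x(z)E_{12}$ and $z(\sigma_v)_{11}=z(\sigma_v)_{22}$. By reciprocity, $\langle z,a\phi\rangle_v=0$ for all $a\in\CO$. By (\ref{local}), $x(z)\in\lambda^t\CO_k$. The classes with $x(z)=0$ lie in the old Selmer group, and there they lie in a submodule of colength at least $t$, because of $\psi$. So the length changes by at most $(k-t)-t<0$. This proves Claim 3.

\subsubsection*{Passing to the limit}

From now on $\Sigma$ is fixed. By Claim 3, the dual Selmer group for the images of the $\CZ_v'$ is killed by $\lambda^{j'}$. So the obstruction to lifting $\rho_m\bmod\lambda^{m-j'}$ to $\CO_{m-j'+k}$ vanishes on it. This obstruction therefore equals $\sum\langle z_v,\cdot\rangle_v$ with $z_v\in\CZ_v'$.

Each $z_v$ is realized by a change of the local lift over $\CO$. Up to conjugation by $P_{m-j'}$, we multiply $\rho_v(\sigma_v)$ by some $\exp(\lambda^{m-j'}Y)$, and at a regular place we also change $x$ by a multiple of $\lambda^{m-j'}$. We obtain a lift of level $m-j'+k>m$, together with local lifts, all congruent to the old ones modulo $\lambda^{m-j'}$.

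Since $m-j'\geq k$, the module $M_k$ and the images of the $\CZ_v'$ are unchanged. So the step can be repeated indefinitely, and the lifts converge to a representation $\rho:G_\Sigma\to\GL_n(\CO)$. Its reduction modulo $\lambda^2$ is full, so its image contains $P$. At a place of $\Sigma_0$, the restriction to $I_v$ has only been conjugated, by a convergent product of matrices. At the other places it has remained unipotent. This proves Theorem \ref{tech}. \qed

\end{document}
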